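\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\A}{\mathcal A}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Invisibility for Uniformly Smooth Isotropic Media]
{Invisibility and Prescribed Scattering at High Frequency for Uniformly Smooth Isotropic Media in the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a smooth refractive index in the plane, equal to $1$ outside a given annulus, whose small perturbations realize every scattering matrix at high frequency. More precisely, for every large wave number $k$, every unitary reciprocal matrix on the first $O(k)$ angular modes is attained up to an error $e^{-\mu k}$ by a real perturbation of size $O(1/k)$ in $C^\infty$. Along a sequence of wave numbers the perturbation is exponentially small. In particular, isotropic media with index at least $1$, and with all derivatives bounded independently of $k$, can be invisible from all directions to exponential accuracy. With an exponentially small absorption they also hide every passive object. The proof couples the waves transversal to a closed geodesic of a round sphere to the spherical harmonics tangential to it.
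\end{abstract}

\maketitle

\section{Introduction}

Let $k>0$, and consider the Helmholtz equation
\begin{equation}\label{helm}
(\Delta+k^2q)u=0\qquad\text{in }\R^2.
\end{equation}
The coefficient $q\in L^\infty(\R^2)$ is the square of the refractive index. We always assume that $q-1$ has compact support and that $\im q\ge0$. Write $e_m=e^{im\theta}$, and normalize $L^2(S^1)$ so that these functions are orthonormal. For each $g=\sum g_me_m\in L^2(S^1)$ there is a unique solution of \eqref{helm} which, for large $r=|x|$, has the form
\begin{equation}\label{inout}
u=\sum_m\Big(g_mH^{(2)}_{|m|}(kr)+g'_mH^{(1)}_{|m|}(kr)\Big)e_m .
\end{equation}
The \emph{scattering matrix} is the operator $S_k(q):g\mapsto g'$. It is the identity when $q=1$. For real $q$ it is unitary, and it is \emph{reciprocal}, meaning that $S\,\overline{Sg}=\overline g$. We denote by $\sigma_k(q,\omega)$ the total cross section for the plane wave with direction $\omega$, that is, the integral of the squared modulus of its far field pattern.

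No smooth $q\ne1$ is exactly invisible. This follows from the uniqueness theorem of Bukhgeim \cite{Bu}, the planar counterpart of Nachman's theorem \cite{Na}. Leonhardt \cite{Le} observed that uniqueness does not prevent the imperfections of invisibility from being very small. Arguing by geometrical optics, he predicted that they can be made exponentially small for devices much larger than the wavelength. His design is planar and isotropic, but its index has zeros. He also remarked that Fermat's principle seems to force the index below $1$ somewhere. Chen, Leonhardt and Tyc \cite{CLT} later found that a related singular design, which contains a Maxwell fish eye, works well for waves at the eigenfrequencies of the fish eye. For rays some singularity is unavoidable, since Wen \cite{We} proved that the flat disc is determined by its scattering relation.

The rigorous theory of approximate cloaking has mostly used coefficients which degenerate as the error tends to zero. Kohn, Onofrei, Vogelius and Weinstein \cite{KOVW} blow up a disc of radius $\varrho$ and add a lossy layer. Their cloak is anisotropic and works for arbitrary contents, and its error in the plane is of order $1/|\log\varrho|$. Greenleaf, Kurylev, Lassas and Uhlmann \cite{GKLU} obtain isotropic approximate cloaks in $\R^3$ by homogenization. At a fixed frequency, uniqueness and compactness show that media which stay away from $1$ and become invisible cannot remain bounded in $C^\infty$.

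More is possible if one gives up most directions. Bonnet-Ben Dhia, Chesnel and Nazarov \cite{BCN} construct penetrable inclusions which are invisible for finitely many incident and scattering directions. Lakshtanov, Sleeman and Vainberg \cite{LSV} prove that a certain obstacle is almost invisible from one direction along a sequence of high frequencies. These results leave open the following version of Leonhardt's prediction, in which we have added the requirement of uniform regularity.

\begin{question}\label{question}
Are there isotropic media $q_k$, bounded away from $0$ and bounded in $C^\infty$ uniformly in $k$, which hide a fixed region from all directions as $k\to\infty$? Can the error be exponentially small?
\end{question}

The purpose of this paper is to answer both parts affirmatively. Invisibility will be a special case of a more general statement, in which the whole scattering matrix is prescribed. Fix $0<r_0<r_1$ and let $\A=\{r_0<|x|<r_1\}$.

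\begin{definition}
Let $\mathcal U(R)$ be the set of unitary reciprocal operators $S$ on $L^2(S^1)$ such that $Se_m=e_m$ for $|m|>R$. An \emph{object} is a function $p\in L^\infty(\R^2)$ which vanishes for $|x|>r_0$ and satisfies $\im p\ge0$.
\end{definition}

No bound is imposed on the size of an object. We measure errors in the norm
\[
\|D\|_*^2=\sum_m(1+m^2)\|De_m\|^2,
\]
which dominates the Hilbert--Schmidt norm.

\begin{theorem}[Main Theorem]\label{main}
Let $\Gamma,\mu>0$. There are a radial function $q_*\ge1$ with $q_*-1\in C_0^\infty(\A)$, and positive constants $L,k_0,C_0,C_1,\dots$, with the following property. For every $k\ge k_0$ and every $S\in\mathcal U(\Gamma k)$ there are real functions $q\ge1$ and $w\ge0$, with $q-1,w\in C_0^\infty(\A)$, such that
\begin{equation}\label{small}
\|q-q_*\|_{C^j}\le C_jk^{-1},\qquad \|w\|_{C^j}\le C_je^{-\mu k},\qquad j=0,1,2,\dots,
\end{equation}
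and such that for every object $p$,
\begin{equation}\label{mainbound}
\int_0^1\|S_k(q+sw+p)-S\|_*^2\,ds+\|S_k(q+iw+p)-S\|_*^2\le e^{-2\mu k}.
\end{equation}
If $L^2k^2=N(N+1)$ for an integer $N$, then also $\|q-q_*\|_{C^j}\le C_je^{-\mu k}$.
\end{theorem}

In particular, taking $p=0$, there is an $s\in[0,1]$ for which the smooth, real medium $q+sw\ge1$ has scattering matrix within $e^{-\mu k}$ of $S$.

\begin{remark}
The annulus may be arbitrarily thin, and $\Gamma$ and $\mu$ may be arbitrarily large. The contrast of $q_*$ depends on these choices, but not on $k$, $S$ or $p$. The perturbation of $q_*$ does depend on $k$ and $S$. We do not claim that one medium works at infinitely many frequencies, and our proof is specific to the plane.
\end{remark}

The choice $S=I$ answers Question \ref{question}.

\begin{corollary}\label{cloak}
Let $\mu>0$. For all large $k$ there are $q\ge1$ and $w\ge0$, with $q-1,w\in C_0^\infty(\A)$ and satisfying \eqref{small}, such that for every object $p$,
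\[
\sup_\omega\sigma_k(q+iw+p,\omega)\le e^{-2\mu k}.
\]
Moreover, for every object $p$, the lossless cloaks $q+sw$ satisfy
\[
\sup_\omega\sigma_k(q+sw+p,\omega)\le e^{-\mu k}
\]
for all $s\in[0,1]$ outside a set of measure at most $e^{-\mu k}$.
\end{corollary}

Other choices of $S$ show that the $C^\infty$ limit of a family of media does not determine the high frequency limit of its cross section.

\begin{corollary}\label{cross}
Let $q_*$ be as in Theorem \ref{main} and let $0\le\sigma\le8\Gamma$. There are real $q_k\ge1$, with $q_k-1\in C_0^\infty(\A)$ and $q_k\to q_*$ in $C^\infty$, such that $\sigma_k(q_k,\omega)\to\sigma$ uniformly in $\omega$ as $k\to\infty$.
\end{corollary}

The last corollary concerns the inverse problem. Nagayasu, Uhlmann and Wang \cite{NUW} proved a stability estimate for boundary data in dimensions $n\ge3$. Its logarithmic term decays with $k$, while its Lipschitz constant grows exponentially, and they expected such growth to be genuine because of trapped rays. See \cite{R1,R2} for recent work on stability and instability at high frequency. For far field data in the plane, we find that exponential growth is needed even when one of the two media is the vacuum.

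\begin{corollary}\label{instability}
For every $\mu>0$ there is a family $\mathcal B$ of real media $q\ge1$, with $q-1\in C_0^\infty(\A)$ and bounded in every $C^j$, with the following property. Suppose that $\alpha>0$, $\nu\ge0$, $d(k)\to0$, and that
\[
\|q-1\|_{H^{-\nu}}\le C(k)\,\|S_k(q)-I\|_*^\alpha+d(k)
\]
for all $q\in\mathcal B$ and all large $k$. Then $C(k)\ge ce^{\alpha\mu k}$ for some $c>0$ and all large $k$.
\end{corollary}

Let us describe the construction. Near a circle, $q_*$ is a Maxwell fish eye of large index, so that \eqref{helm} becomes the eigenvalue equation on a band about the equator of a round sphere. Waves arriving from outside cross the equator transversally. The spherical harmonics which run along the equator are trapped, and they all have the same frequency. An angular grating of exponentially small amplitude $\eta$ couples the two families. A second perturbation, of amplitude $\eta^2$, acts on the trapped harmonics as an arbitrary symmetric matrix. Together they turn the equator into a mirror whose law of reflection we can choose.

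That a weakly coupled bound state can change scattering completely is the mechanism of Fano resonances \cite{Fa} and of guided-mode resonance filters \cite{WM}. Fish eye eigenfrequencies were used for cloaking in \cite{CLT}. That potentials realize all symmetric matrices on an eigenspace of $S^2$ is the transversality property studied by Colin de Verdi\`ere \cite{CdV}.

The paper is arranged as follows. In \S2 we define $q_*$ and reduce Theorem \ref{main} to three propositions. In \S3 we pass from approximate to exact solutions by spectral averaging. In \S4 we estimate the transversal waves and construct the grating. In \S5 we estimate the tangential waves, complete the construction, and prove the corollaries. The appendix contains the lemma on symmetric matrices.

A dilation changes $k$, $\Gamma$ and $\mu$ by constant factors and preserves the scattering matrix. We may therefore assume that $r_0=e^{-T}$ and $r_1=e^T$, and we put $\delta=T/10$. We may also assume that $\Gamma\ge1$. The letters $c$ and $C$ denote positive constants which never depend on $k$, $S$ or $p$.

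\section{Reductions and the Tangential--Transversal Decomposition}

Write $x=e^t(\cos\theta,\sin\theta)$, so that $\A=\{|t|<10\delta\}$, and let $\rho=4(1+r^2)^{-2}$. Stereographic projection identifies the metric
\[
\rho\,dx^2=\sech^2t\,(dt^2+d\theta^2)
\]
with that of the unit sphere $S^2$, and the circle $t=0$ with the equator. For a positive integer $N$ put
\[
\la=N(N+1),\qquad Q=\Delta_{S^2}+\la.
\]
Then
\begin{equation}\label{conformal}
\Delta+\la\rho=\rho\,Q,\qquad \sech^2t\;Q=\partial_t^2+\partial_\theta^2+\la\sech^2t.
\end{equation}

We fix four smooth functions of $t$ with values in $[0,1]$:
\begin{align*}
&\chi=1\ \text{for }|t|\le3\delta, && \operatorname{supp}\chi\subset\{|t|<4\delta\},\\
&\chi_1=1\ \text{for }|t|\le5\delta, && \operatorname{supp}\chi_1\subset\{|t|<6\delta\},\\
&\chi_2=1\ \text{for }7\delta\le t\le8\delta, && \operatorname{supp}\chi_2\subset\{6\delta<t<9\delta\},\\
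&\chi_3=1\ \text{for }t\ge8\delta, && \operatorname{supp}\chi_3\subset\{t>7\delta\}.
\end{align*}
Define
\[
q_\ell=1+\chi_1(\ell^2\rho-1),\qquad q_*=q_L.
\]
The constant $L>1$ is chosen below, so large that $(L-1)^2\rho\ge2$ on $\A$. Given a large $k$, let $N$ be the largest integer with $N(N+1)\le L^2k^2$, and set $\ell=\sqrt\la/k$. Then
\begin{equation}\label{ell}
L-2/k\le\ell\le L,\qquad Lk/2\le N\le Lk.
\end{equation}
We have $q_\ell\ge1$ everywhere. On $|t|\le5\delta$ we have $q_\ell\ge2$ and $\Delta+k^2q_\ell=\rho\,Q$.

The first proposition says that it is enough to construct approximate solutions which vanish on the region to be hidden.

\begin{proposition}\label{approx}
Let $q$ be real and $h\ge0$, with $q-1,h\in C_0^\infty(\A)$, and put $w=k^{-2}h$. Suppose that for each integer $m$ there is a function $U_m\in C^\infty(\R^2)$ which vanishes for $r\le r_0$ and, for $r\ge r_1$, equals \eqref{inout} with $g=e_m$ and $g'=Se_m$. Suppose also that $f_m=(\Delta+k^2q)U_m$ vanishes wherever $h$ does. Then for every object $p$, the left side of \eqref{mainbound} is at most $3\mathcal E$, where
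\[
\mathcal E=\sum_m(1+m^2)\int_{h>0}\Big(\frac{|f_m|^2}{h}+h|U_m|^2\Big)\,dx.
\]
\end{proposition}

The second proposition bounds the solutions for the unperturbed medium. What matters is that the exponential rate does not depend on $L$. We write $\|v(t)\|$ for the $L^2(S^1)$ norm of $v(t,\cdot)$.

\begin{proposition}\label{growth}
Let $\gamma\ge1$ and $B(\gamma)=2\gamma^2+2T\gamma$. Let $v$ solve $(\Delta+k^2q_\ell)v=0$ for $r>0$ and equal \eqref{inout} for $t\ge6\delta$, where $\|g\|,\|g'\|\le1$ and $g_m=g'_m=0$ for $|m|>\gamma k$. Then
\[
\sup_{|t|\le T}\big(\|v(t)\|+\|\partial_tv(t)\|\big)\le Ck\,e^{B(\gamma)k},
\]
where $C$ depends only on $\gamma$, $\delta$ and $L$.
\end{proposition}

The third proposition constructs the mirror. Let $K$ be an integer with $1\le K\le N/10$. We call a function of $(t,\theta)$ \emph{transversal} if its Fourier series in $\theta$ contains only frequencies $|m|\le K$, and \emph{tangential} if it contains only frequencies $|m|\ge N-4K$. The names refer to the rays: a wave of frequency $m$ meets the equator at an angle whose cosine is about $m/N$. For two real solutions of $Qv=0$ on a band, the Wronskian
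\[
\Omega(v,v')=\int_0^{2\pi}(v\,\partial_tv'-v'\,\partial_tv)\,d\theta
\]
does not depend on $t$. Put
\[
Z=\{|t|\le4\delta\},\qquad [v]=\sup_{|t|\le4\delta}\big(\|v(t)\|+\|\partial_tv(t)\|\big).
\]

\begin{proposition}\label{mirror}
There are $c_0>0$, $\Lambda\ge10$ and $N_0$, depending only on $\delta$, for which the following holds. Suppose that
\[
N\ge N_0,\qquad 1\le K\le N/\Lambda,\qquad e^{-c_0N/3}\le\eta\le1.
\]
Let $\mathcal L$ be a real vector space of real transversal solutions of $Qv=0$ on $|t|<5\delta$, on which $\Omega$ vanishes identically. Then there is a real $\Phi\in C_0^\infty(\{|t|<4\delta\})$ with
\begin{equation}\label{Phi}
\|\Phi\|_{C^j}\le C_jN^{j+5}\eta,
\end{equation}
and for every $v\in\mathcal L$ there is a smooth function $U$ on $|t|<5\delta$, equal to $0$ for $t\le-4\delta$ and to $v$ for $t\ge4\delta$, such that
\begin{equation}\label{Ubound}
\eta\,\|U\|_{L^2(Z)}+\eta^{-2}\|(Q+\Phi)U\|_{L^2(Z)}\le CN^{13}[v].
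\end{equation}
The constants $C$ and $C_j$ depend only on $\delta$ and $j$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}, assuming the three propositions]
We choose the parameters in the following order:
\begin{gather*}
\eps=e^{-(2B(\Gamma)+3\mu)k},\qquad \Gamma_1=\max\{\Gamma,\,5e^T,\,B(\Gamma)+3\mu\},\\
K=\lfloor\Gamma_1k\rfloor,\qquad \eta=e^{-(2B(\Gamma_1)+3\mu)k}.
\end{gather*}
None of them depends on $L$. We now fix $L$, requiring in addition that
\[
L\ge2\Lambda\Gamma_1,\qquad L\ge6\,(2B(\Gamma_1)+3\mu)/c_0.
\]
By \eqref{ell}, the conditions on $N$, $K$ and $\eta$ in Proposition \ref{mirror} hold for large $k$.

Let $E$ be the span of the $e_m$ with $|m|\le K$. It is invariant under $S$. For $g\in E$, let $v_g$ be the solution in Proposition \ref{growth} with $g'=Sg$, obtained by solving an ordinary differential equation for each Fourier coefficient. Set
\[
\mathcal L=\{v_g:\ g\in E,\ Sg=\overline g\}.
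\]
If $Sg=\overline g$, then $v_g=2\re\sum g_mH^{(2)}_{|m|}(kr)e_m$ for large $r$, so $v_g$ is real. If $g_1$ and $g_2$ are two such vectors, the Wronskian identity for Hankel functions shows that $\Omega(v_{g_1},v_{g_2})$ is a constant multiple of $\im\langle g_1,g_2\rangle$. Here we may compute $\Omega$ at large $t$, since $q_\ell$ is real. But
\[
\langle g_1,g_2\rangle=\langle Sg_1,Sg_2\rangle=\overline{\langle g_1,g_2\rangle},
\]
so $\Omega$ vanishes on $\mathcal L$. Let $\Phi$ be given by Proposition \ref{mirror}, and define
\[
q=q_\ell+k^{-2}\rho\,\Phi,\qquad h=\eta^3\chi_1+\eps\chi_2,\qquad w=k^{-2}h.
\]
Since $\eta,\eps\le e^{-3\mu k}$, the bounds \eqref{ell} and \eqref{Phi} give \eqref{small}. They also give the last assertion of the theorem, because $\ell=L$ in that case. As $q_\ell\ge2$ on the support of $\Phi$, we have $q\ge1$ for large $k$. It remains to define the functions $U_m$ and to estimate $\mathcal E$.

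Suppose first that $|m|\le K$. By reciprocity, $g\mapsto\overline{Sg}$ is an antilinear isometric involution of $E$. Hence $e_m=g_1+ig_2$, where $g_n\in E$, $Sg_n=\overline{g_n}$ and $\|g_n\|\le1$. Let $U^{(n)}$ be the function which Proposition \ref{mirror} attaches to $v_{g_n}$, extended inward by $0$ and outward by $v_{g_n}$. Put $U_m=U^{(1)}+iU^{(2)}$. Then $U_m=v_{e_m}$ for $t\ge4\delta$. The error $f_m$ is supported in $Z$, where $f_m=\rho(Q+\Phi)U_m$ and $h=\eta^3$. By \eqref{Ubound}, and Proposition \ref{growth} with $\gamma=\Gamma_1$,
\[
\int\frac{|f_m|^2}{h}+\int\eta^3\chi_1|U_m|^2\le CN^{26}k^2\,\eta\,e^{2B(\Gamma_1)k}\le Ck^{28}e^{-3\mu k}.
\]
On the support of $\chi_2$ we have a better bound for $U_m$. If $|m|\le\Gamma k$, then $Se_m$ has frequencies at most $\Gamma k$, and Proposition \ref{growth} applies with $\gamma=\Gamma$. If $\Gamma k<|m|\le K$, then $U_m=2J_{|m|}(kr)e_m$ there, so $|U_m|\le2$. In both cases
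\[
\int\eps\chi_2|U_m|^2\le Ck^2\eps\,e^{2B(\Gamma)k}=Ck^2e^{-3\mu k}.
\]

For $|m|>K$ put $U_m=2\chi_3J_{|m|}(kr)e_m$. Then $f_m=2[\Delta,\chi_3]J_{|m|}(kr)e_m$ is supported where $h=\eps$. For $0\le y\le ke^T$ and $n\ge K\ge4e^Tk$ we have
\[
|J_n(y)|\le\frac{(y/2)^n}{n!}\le\Big(\frac{ey}{2n}\Big)^n\le e^{-n}.
\]
Together with $2J_n'=J_{n-1}-J_{n+1}$, this gives
\[
\int\frac{|f_m|^2}{h}+\int h|U_m|^2\le Ck^2\eps^{-1}e^{-2|m|}.
\]
These terms contribute at most $Ck^4\eps^{-1}e^{-2\Gamma_1k}\le Ck^4e^{-3\mu k}$ to $\mathcal E$.

Altogether $\mathcal E\le Ck^{31}e^{-3\mu k}$, and \eqref{mainbound} follows from Proposition \ref{approx} when $k$ is large.
\end{proof}

\section{Spectral Averaging and Proof of Proposition \ref{approx}}

We have no resolvent bound for the medium $q+p$, since the object is arbitrary. The following form of the spectral averaging principle (compare Simon and Wolff \cite{SW}) takes its place.

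Let $q$, $h$ and $p$ be as in Proposition \ref{approx}. For $\im z\ge0$ and compactly supported $f\in L^2$, let $R_zf$ be the outgoing solution $u$ of
\[
\big(\Delta+k^2(q+p)+zh\big)u=-f.
\]
The potential is bounded and has nonnegative imaginary part. So Rellich's lemma and unique continuation give uniqueness, and the Fredholm alternative for the Lippmann--Schwinger equation gives existence; see \cite[Chapter 8]{CK}. That equation is affine in $z$. Hence $R_zf$ is holomorphic in $z$, with values in $L^2_{\rm loc}$, near the closed upper half plane. For large $r$ we have
\[
R_zf=\sum_m(\mathcal F_zf)_m\,H^{(1)}_{|m|}(kr)\,e_m,
\]
which defines $\mathcal F_zf\in L^2(S^1)$.

\begin{lemma}\label{average}
Suppose that $f$ vanishes wherever $h$ does, and that $X=\int_{h>0}|f|^2/h$ is finite. Then
\[
4\|\mathcal F_if\|^2\le X,\qquad 4\int_\R\|\mathcal F_sf\|^2\,ds\le\pi X.
\]
\end{lemma}

\begin{proof}
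Let $u=R_zf$ and $G(z)=\int u\overline f\,dx$. By the Wronskian identity, the flux $\im\int\overline u\,\partial_ru$ through a large circle equals $4\|\mathcal F_zf\|^2$. Green's formula therefore gives
\begin{equation}\label{flux}
\im G(z)=4\|\mathcal F_zf\|^2+\int\big(k^2\im p+h\im z\big)|u|^2\,dx.
\end{equation}
For $z=iy$ with $y>0$, it follows that
\[
y\int h|u|^2\le|G(iy)|\le X^{1/2}\Big(\int h|u|^2\Big)^{1/2}.
\]
Thus $|G(iy)|\le X/y$. Taking $y=1$ in \eqref{flux} proves the first bound.

The function $\im G$ is nonnegative and harmonic in the upper half plane, and continuous up to the real axis. So it dominates the Poisson integral of its boundary values:
\[
\frac1\pi\int_\R\frac{y^2}{s^2+y^2}\,\im G(s)\,ds\le y\im G(iy)\le X.
\]
Let $y\to\infty$ and use \eqref{flux} again to obtain the second bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{approx}]
Since $pU_m=0$, we have
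\[
\big(\Delta+k^2(q+zw+p)\big)U_m=f_m+zhU_m.
\]
Hence $U_m+R_z(f_m+zhU_m)$ is the exact solution with incoming data $e_m$, and
\[
\big(S_k(q+zw+p)-S\big)e_m=\mathcal F_zf_m+z\,\mathcal F_z(hU_m).
\]
For $|z|\le1$ the squared norm of the right side is at most $2\|\mathcal F_zf_m\|^2+2\|\mathcal F_z(hU_m)\|^2$. Apply Lemma \ref{average} to $f_m$ and to $hU_m$, multiply by $1+m^2$, and sum over $m$. The left side of \eqref{mainbound} is then at most $\frac{\pi+1}2\mathcal E\le3\mathcal E$.
\end{proof}

\section{Transversal Bounds and Proof of Proposition \ref{growth}}

\begin{proof}[Proof of Proposition \ref{growth}]
Let $H_n$ denote either Hankel function, evaluated at $y=ke^T\ge k\ge1$. The values $H_0$ and $H_1$ are bounded, and
\[
H_{n+1}=\frac{2n}{y}H_n-H_{n-1},\qquad 2H_n'=H_{n-1}-H_{n+1}.
\]
So $|H_n|+|H_n'|\le C(1+2\gamma)^{\gamma k}\le Ce^{2\gamma^2k}$ for $0\le n\le\gamma k$.

The Fourier coefficients of $v$ solve $v_m''+(k^2b-m^2)v_m=0$, where $b=e^{2t}q_\ell>0$. Put
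\[
E_m=|v_m'|^2+k^2(b+\gamma^2)|v_m|^2.
\]
For $|m|\le\gamma k$,
\[
|E_m'|=\Big|2(m^2+\gamma^2k^2)\re(v_m\overline{v_m'})+k^2b'|v_m|^2\Big|\le\Big(2\gamma k+\frac{|b'|}{b}\Big)E_m.
\]
The integral of $|b'|/b$ over $[-T,T]$ is bounded in terms of $\delta$ and $L$. By Gronwall's inequality, for $|t|\le T$,
\[
E_m(t)\le Ce^{4T\gamma k}E_m(T)\le Ck^2e^{2B(\gamma)k}\big(|g_m|^2+|g_m'|^2\big).
\]
Summing over $m$ completes the proof.
\end{proof}

We now begin the proof of Proposition \ref{mirror}. Until it is finished, constants depend only on $\delta$ and on the number of derivatives involved, and $N$ is large. Norms and inner products of functions on the sphere are those of $L^2(S^2)$ unless otherwise indicated.

By \eqref{conformal}, the equation $Q(y(t)e_m)=0$ reads
\begin{equation}\label{ode}
y''+(\la\sech^2t-m^2)y=0.
\end{equation}
Let $c_m$ be the even solution with $c_m(0)=1$, and let $s_m$ be the odd solution with $s_m'(0)=N$. For $1\le m\le N$, the associated Legendre function $P_N^m(\tanh t)$ solves \eqref{ode} and has the parity of $N-m$. Put $y_m=c_m$ if $N-m$ is even, and $y_m=s_m$ otherwise. Then $y_me_{\pm m}$ is a spherical harmonic of degree $N$. Finally, let $I_N=\{|t|\le1/(2N)\}$.

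\begin{lemma}\label{local}
For $|m|\le N$ and $t\in I_N$,
\begin{equation}\label{cs}
\frac34\le c_m(t)\le1,\qquad\frac34\le\frac{s_m(t)}{Nt}\le1.
\end{equation}
For $1\le m\le N$,
\begin{equation}\label{ynorm}
\frac cN\le\int_\R y_m^2\sech^2t\,dt\le5N.
\end{equation}
\end{lemma}

\begin{proof}
On $I_N$ we have $\sech^2t\ge1-t^2\ge N/(N+1)$, and hence $0\le\la\sech^2t-m^2\le2N^2$. For $t\ge0$, both solutions are therefore concave as long as they are nonnegative. Integrating \eqref{ode} twice gives
\[
1-N^2t^2\le c_m\le1,\qquad Nt\,(1-N^2t^2/3)\le s_m\le Nt.
\]
These bounds persist on all of $I_N\cap\{t\ge0\}$, and \eqref{cs} follows by parity. The lower bound in \eqref{ynorm} follows from \eqref{cs}.

For the upper bound let $E=(y_m')^2+(\la\sech^2t-m^2)y_m^2$. Then $E(0)\le\la$, $E(t)\to0$ as $t\to\infty$, and $E'=-2\la\,y_m^2\sech^2t\,\tanh t$. So
\[
\int_0^\infty y_m^2\sech^2t\,\tanh t\,dt\le\frac12.
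\]
Now use $|y_m|\le1$ on $I_N$, and $|\tanh t|\ge1/(4N)$ off $I_N$.
\end{proof}

Let $\mathcal H$ be the space of real spherical harmonics of degree $N$, and let $\Pi$ be the orthogonal projection onto it. Set $M=N-K$. The trapped waves which we shall use form the space $\mathcal R\subset\mathcal H$ of functions
\begin{equation}\label{phi}
\phi=2\re\sum_{|m|\le K}z_m\,y_{M+m}\,e_{M+m},\qquad z_m\in\mathbb C.
\end{equation}
In other words, $\mathcal R$ consists of the elements of $\mathcal H$ whose frequencies have modulus in $[N-2K,N]$.

Fix an even function $\beta_0\in C_0^\infty((-\frac12,\frac12))$ which is nonnegative and not identically zero. The grating is
\begin{equation}\label{V}
V=2\cosh^2t\;\re\big(\beta(t)e_M\big),\qquad \beta(t)=\beta_0(Nt)(1+iNt).
\end{equation}
It is supported in the interior of the band $t\in I_N$, and $\|V\|_{C^j}\le C_jN^j$. For $\phi$ as in \eqref{phi}, the product $V\phi$ splits into a transversal and a tangential part,
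\begin{equation}\label{split}
V\phi=F^\perp+F^\parallel.
\end{equation}
The frequencies of $F^\parallel$ have modulus in $[2M-K,2M+K]$, and
\begin{equation}\label{Fm}
\sech^2t\;F^\perp=\sum_{|m|\le K}F_me_m,\qquad F_m=\overline\beta\,z_m\,y_{M+m}+\beta\,\overline{z_{-m}}\,y_{M-m}.
\end{equation}
The next lemma shows that the source $F^\perp$ can emit any transversal wave outward while emitting nothing inward. Write
\[
|v|_0^2=\|v(0)\|^2+N^{-2}\|\partial_tv(0)\|^2,
\]
and note that $|v|_0\le[v]$.

\begin{lemma}\label{grating}
To each real transversal solution $v$ of $Qv=0$ on $|t|<5\delta$ one can attach $\phi\in\mathcal R$ and a smooth real transversal function $u^\perp$, both linear in $v$, such that
\[
Qu^\perp=-F^\perp,\qquad u^\perp=0\ \text{ for }t\le-\tfrac1{2N},\qquad u^\perp=v\ \text{ for }t\ge\tfrac1{2N}.
\]
Moreover,
\begin{equation}\label{phibound}
cN|v|_0\le\|\phi\|\le CN^3|v|_0,\qquad \sup_{t\in I_N}\|u^\perp(t)\|\le C|v|_0.
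\end{equation}
\end{lemma}

\begin{proof}
Write $v=\sum_{|m|\le K}(a_mc_m+b_ms_m)e_m$, so that $|v|_0^2=\sum(|a_m|^2+|b_m|^2)$. Given the numbers $z_m$, define $u^\perp=\sum u_me_m$ by
\begin{equation}\label{duhamel}
u_m(t)=\frac1N\int_{-\infty}^t\big(c_m(t)s_m(\tau)-s_m(t)c_m(\tau)\big)F_m(\tau)\,d\tau.
\end{equation}
Then $Qu^\perp=-F^\perp$, and $u^\perp=0$ for $t\le-1/(2N)$. We have $u^\perp=v$ for $t\ge1/(2N)$ exactly when
\begin{equation}\label{moments}
\int F_ms_m\,dt=Na_m,\qquad\int F_mc_m\,dt=-Nb_m.
\end{equation}
The equations for $-m$ are the conjugates of those for $m$, so we only consider $0\le m\le K$.

The functions $y_{M+m}$ and $y_{M-m}$ have the same parity. Let $Y$ be the one of $c_m,s_m$ with that parity, and let $\widetilde Y$ be the other. Put
\[
\alpha_\pm=\int\beta_0(Nt)\,y_{M\pm m}Y\,dt,\qquad \widetilde\alpha_\pm=\int Nt\,\beta_0(Nt)\,y_{M\pm m}\widetilde Y\,dt.
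\]
By \eqref{cs}, all four integrands lie between $\frac9{16}(Nt)^2\beta_0(Nt)$ and $\beta_0(Nt)$. So the four integrals lie in $[c/N,C/N]$. Odd integrands contribute nothing, and \eqref{Fm} gives
\[
\int F_mY\,dt=\alpha_+z_m+\alpha_-\overline{z_{-m}},\qquad \int F_m\widetilde Y\,dt=-i\big(\widetilde\alpha_+z_m-\widetilde\alpha_-\overline{z_{-m}}\big).
\]
For $m>0$ this is a linear system in $z_m$ and $\overline{z_{-m}}$, whose determinant has modulus $\alpha_+\widetilde\alpha_-+\alpha_-\widetilde\alpha_+\ge cN^{-2}$. For $m=0$ the two expressions are $2\alpha_+\re z_0$ and $2\widetilde\alpha_+\im z_0$, while $a_0$ and $b_0$ are real. In both cases \eqref{moments} has a unique solution, and
\[
cN^2(|a_m|+|b_m|)\le|z_m|+|z_{-m}|\le CN^2(|a_m|+|b_m|).
\]
The bounds for $\|\phi\|$ now follow from \eqref{ynorm}. Finally, \eqref{cs} and \eqref{duhamel} give $|u_m|\le CN^{-2}(|z_m|+|z_{-m}|)$ on $I_N$, which proves the bound for $u^\perp$.
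\end{proof}

\section{Tangential Bounds and Proof of Proposition \ref{mirror}}

Away from the equator, $Q$ is coercive on tangential functions. This leads to exponential decay by the weighted energy method of Agmon \cite{Ag}.

\begin{lemma}\label{decay}
There are $c_0>0$ and $\Lambda\ge10$, depending only on $\delta$, such that the following holds for large $N$ and $K\le N/\Lambda$. If $u\in C^\infty(S^2)$ is real and tangential, and $\tau\in\{\delta,2\delta\}$, then
\[
\|u\|_{H^1(|t|\ge\tau+\delta)}\le CNe^{-c_0N}\|u\|+C\|Qu\|_{L^2(|t|\ge\tau)}.
\]
\end{lemma}

\begin{proof}
If $f\in H^1(S^2)$ is tangential and supported in $|t|\ge\delta$, then
\[
\|\nabla f\|^2\ge\|\cosh t\;\partial_\theta f\|^2\ge(N-4K)^2\cosh^2\delta\,\|f\|^2.
\]
For $\Lambda$ and $N$ large, the last coefficient is at least $(1+\frac12\sinh^2\delta)\la$. Hence there is $\kappa=\kappa(\delta)>0$ such that
\begin{equation}\label{coercive}
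\|\nabla f\|^2-\la\|f\|^2\ge2\kappa\big(\|\nabla f\|^2+N^2\|f\|^2\big).
\end{equation}
Define $a>0$ by $2a^2\cosh^2(3\delta)=\kappa$, and put $c_0=a\delta$ and $d=(e^{c_0N}-1)^{-1}$. Let $\psi$ be the Lipschitz function which equals $0$ for $|t|\le\tau$, equals $1$ for $|t|\ge\tau+\delta$, and is given by
\[
\psi=d\,\big(e^{aN(|t|-\tau)}-1\big)
\]
in between. There $|\partial_t\psi|=aN(\psi+d)$, so $|\nabla\psi|^2\le\kappa N^2(\psi^2+d^2)$ almost everywhere. Integration by parts gives
\[
\|\nabla(\psi u)\|^2-\la\|\psi u\|^2=\|u\nabla\psi\|^2-\langle\psi u,\psi Qu\rangle.
\]
Applying \eqref{coercive} to $f=\psi u$, we obtain
\[
\kappa\big(\|\nabla(\psi u)\|^2+N^2\|\psi u\|^2\big)\le\kappa N^2d^2\|u\|^2+\|\psi u\|\,\|\psi Qu\|.
\]
The lemma follows after absorbing $\|\psi u\|$ into the left side.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mirror}]
We look for a potential $\eta V+\eta^2W$ and for solutions of the form $\eta^{-1}\phi+u_0+\eta u_1$. The terms of order $\eta^{-1}$, $1$ and $\eta$ cancel if
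\begin{equation}\label{system}
Q\phi=0,\qquad Qu_0=-V\phi,\qquad Qu_1=-Vu_0-W\phi.
\end{equation}
The main point is that one real function $W$ makes the last equation solvable for all $v\in\mathcal L$ at once. Below, $Q^{-1}$ denotes the inverse of $Q$ on $\mathcal H^\perp$. It has norm at most $1$, preserves smoothness, and commutes with rotations.

\smallskip
\noindent\emph{The first two equations.}
Given $v\in\mathcal L$, take $\phi$ and $u^\perp$ from Lemma \ref{grating}. The frequencies of $F^\parallel$ have modulus at least $2N-3K>N$, so $F^\parallel\perp\mathcal H$. Put
\[
u^\parallel=-Q^{-1}F^\parallel,\qquad u_0=u^\perp+u^\parallel.
\]
By \eqref{split}, $Qu_0=-V\phi$ on $|t|<5\delta$. The function $Vu_0$ extends by zero to a smooth function on $S^2$, and \eqref{phibound} gives
\begin{equation}\label{u0}
\|\phi\|+\|u^\parallel\|+\|Vu_0\|\le CN^3|v|_0.
\end{equation}
The frequencies of $Vu_0$ have modulus in $[M-K,M+K]$ or in $[3M-K,3M+K]$. Therefore $Vu_0$ is tangential, and $\Pi(Vu_0)\in\mathcal R$.

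\smallskip
\noindent\emph{The choice of $W$.}
Let $v'\in\mathcal L$ be a second solution, and mark the functions attached to it with a prime. Transversal and tangential functions are orthogonal on each circle. So
\[
\langle Vu_0,\phi'\rangle=\langle u_0,V\phi'\rangle=-\int_{|t|\le\delta}u^\perp\,Q(u'^\perp)-\langle u^\parallel,Q(u'^\parallel)\rangle,
\]
where the integral is taken with respect to area on $S^2$. The last term is symmetric in $v$ and $v'$. To the integral we apply Green's formula, recalling that $u^\perp=0$ near $t=-\delta$ and $u^\perp=v$ near $t=\delta$. The result is
\begin{equation}\label{symmetric}
\langle Vu_0,\phi'\rangle-\langle Vu_0',\phi\rangle=-\Omega(v,v')=0.
\end{equation}

By \eqref{phibound}, the map $v\mapsto\phi$ is injective. Let $\mathcal R_0\subset\mathcal R$ be the image of $\mathcal L$, and let $P$ be the orthogonal projection of $\mathcal H$ onto $\mathcal R_0$. Define $A_0:\mathcal H\to\mathcal R$ by
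\[
A_0\phi=-\Pi(Vu_0)\quad\text{on }\mathcal R_0,\qquad A_0=0\quad\text{on }\mathcal R_0^\perp.
\]
Then $\|A_0\|\le CN^2$ by \eqref{phibound} and \eqref{u0}, and $PA_0$ is symmetric by \eqref{symmetric}. Consequently
\[
A=A_0+A_0^*-PA_0
\]
is symmetric, and $AP=A_0+(PA_0)^*-PA_0=A_0$. The range of $A$ lies in $\mathcal R$, so $A$ vanishes on $\mathcal R^\perp$. Its Hilbert--Schmidt norm is at most $CN^3$.

Lemma \ref{matrix} in the appendix provides a real function $W$, a sum of spherical harmonics of degree at most $2N$, with $\Pi W\Pi=A$ and $\|W\|\le CN^3$. By Sobolev embedding,
\begin{equation}\label{W}
\|W\|_{C^j}\le C_jN^{j+5}.
\end{equation}
The operator $A$ only connects frequencies of modulus in $[N-2K,N]$. By the last part of Lemma \ref{matrix}, the frequencies of $W$ have modulus in $[0,2K]$ or in $[2N-4K,2N]$. It follows that $W\phi$ is tangential for every $\phi\in\mathcal R$.

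\smallskip
\noindent\emph{The third equation.}
For every $v\in\mathcal L$ we now have $\Pi(Vu_0+W\phi)=0$. So
\[
u_1=-Q^{-1}(Vu_0+W\phi)
\]
is well defined, smooth and tangential, and \eqref{system} holds. By \eqref{u0} and \eqref{W},
\begin{equation}\label{u1}
\|u_1\|\le CN^8|v|_0.
\end{equation}
Both $Q\phi$ and $Qu^\parallel$ vanish for $|t|\ge\delta$. Lemma \ref{decay} with $\tau=\delta$ gives
\begin{equation}\label{tail0}
\|\phi\|_{H^1(|t|\ge2\delta)}+\|u^\parallel\|_{H^1(|t|\ge2\delta)}\le CN^4e^{-c_0N}|v|_0.
\end{equation}
For $|t|\ge2\delta$ we have $Qu_1=-W\phi$. Lemma \ref{decay} with $\tau=2\delta$, together with \eqref{W}, \eqref{u1} and \eqref{tail0}, gives
\begin{equation}\label{tail1}
\|u_1\|_{H^1(|t|\ge3\delta)}\le CN^9e^{-c_0N}|v|_0.
\end{equation}

\smallskip
\noindent\emph{Cutting off.}
Define
\[
\Phi=\eta V+\eta^2\chi W,\qquad \Psi=\eta^{-1}\phi+u^\parallel+\eta u_1,\qquad U=u^\perp+\chi\Psi.
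\]
The potential $\Phi$ does not depend on $v$, and it satisfies \eqref{Phi}. The function $U$ vanishes for $t\le-4\delta$ and equals $v$ for $t\ge4\delta$. Since $\|u^\perp\|_{L^2(Z)}\le C[v]$, the bounds \eqref{u0} and \eqref{u1} give $\eta\|U\|_{L^2(Z)}\le CN^8[v]$.

Using \eqref{system}, and the fact that $\chi=1$ on the supports of $V$ and $F^\parallel$, we compute
\begin{align*}
(Q+\Phi)U={}&[Q,\chi]\Psi-\eta\,\chi(1-\chi)W\phi\\
&+\eta^2\Big(Vu_1+\chi W\big(u^\perp+\chi u^\parallel+\eta\chi u_1\big)\Big).
\end{align*}
The commutator $[Q,\chi]$ is a first order operator which does not depend on $N$. Both terms on the first line are supported in $3\delta\le|t|\le4\delta$. By \eqref{W}, \eqref{tail0} and \eqref{tail1}, their norm is at most
\[
CN^9\eta^{-1}e^{-c_0N}[v]\le CN^9\eta^2[v].
\]
By \eqref{u0}, \eqref{W} and \eqref{u1}, the second line has norm at most $CN^{13}\eta^2[v]$. This proves \eqref{Ubound}.
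\end{proof}

Theorem \ref{main} is now proved, and we turn to its corollaries. The Jacobi--Anger expansion shows that the plane wave with direction $\omega$ has incoming coefficients $g_m^\omega=\frac12i^{|m|}e^{-im\omega}$. If $\|D\|_*<\infty$, then $Dg^\omega=\sum g_m^\omega De_m$ converges in $L^2(S^1)$. Since $\sum(1+m^2)^{-1}<4$, the Cauchy--Schwarz inequality and the asymptotics of $H^{(1)}_{|m|}$ give
\begin{equation}\label{sigma}
\|Dg^\omega\|\le\|D\|_*,\qquad \sigma_k(q,\omega)=\frac4k\,\big\|(S_k(q)-I)g^\omega\big\|^2.
\end{equation}

\begin{proof}[Proof of Corollary \ref{cloak}]
Apply Theorem \ref{main} with $\Gamma=1$ and $S=I$. For $k\ge4$, \eqref{sigma} bounds the cross section of any medium $q'$, in every direction, by $\|S_k(q')-I\|_*^2$. The first assertion follows from \eqref{mainbound}. The second follows from \eqref{mainbound} and Chebyshev's inequality.
\end{proof}

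\begin{proof}[Proof of Corollary \ref{cross}]
Let $Se_m=-e_m$ for $|m|\le\sigma k/8$, and $Se_m=e_m$ otherwise. Then $S\in\mathcal U(\Gamma k)$, and
\[
\|(S-I)g^\omega\|^2=2\lfloor\sigma k/8\rfloor+1
\]
for every $\omega$. Apply Theorem \ref{main} with $p=0$, and choose $s\in[0,1]$ so that $q_k=q+sw$ satisfies $\|S_k(q_k)-S\|_*\le e^{-\mu k}$. The claim follows from \eqref{small} and \eqref{sigma}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{instability}]
Theorem \ref{main}, with $S=I$ and $p=0$, gives real media $q_k\ge1$ for $k\ge k_0$, such that $q_k\to q_*$ in $C^\infty$ and $\|S_k(q_k)-I\|_*\le e^{-\mu k}$. Let $\mathcal B$ be the family of these media. It is bounded in every $C^j$ by \eqref{small}. Since $q_*\ne1$, for large $k$ we have
\[
C(k)e^{-\alpha\mu k}\ge\|q_k-1\|_{H^{-\nu}}-d(k)\ge\tfrac12\|q_*-1\|_{H^{-\nu}}>0.\qedhere
\]
\end{proof}

\section{Appendix}

We prove here the lemma used to choose $W$. Its qualitative content is known; see \cite{CdV}. We need a bound which is uniform in $N$, as well as control of the angular frequencies. Let $\mathcal W$ be the sum of the spaces of real spherical harmonics of degrees $0,2,\dots,2N$, where $N\ge1$.

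\begin{lemma}\label{matrix}
For every symmetric operator $A$ on $\mathcal H$ there is a unique $W\in\mathcal W$ with $\Pi W\Pi=A$, and
\[
\|W\|_{L^2(S^2)}\le8\|A\|_{\rm HS}.
\]
Suppose in addition that, in the basis of complex harmonics of orders $-N,\dots,N$, all entries $A_{mm'}$ with $m-m'=n$ vanish. Then the frequency $n$ does not occur in $W$.
\end{lemma}

\begin{proof}
The kernel of $\Pi$ is $\frac{2N+1}{4\pi}P_N(x\cdot y)$, where $P_N$ is the Legendre polynomial. Write $W=\sum_{j=0}^NW_j$, with $W_j$ of degree $2j$. The Funk--Hecke formula gives
\[
\|\Pi W\Pi\|_{\rm HS}^2=\frac{(2N+1)^2}{8\pi}\sum_{j=0}^N\|W_j\|^2\int_{-1}^1P_N^2P_{2j}\,dx.
\]
Let $d_n=4^{-n}\binom{2n}n$. This sequence is decreasing, and $d_N^2\ge1/(4N)$. By the formula of Adams \cite{Ad},
\[
\int_{-1}^1P_N^2P_{2j}\,dx=\frac2{2N+2j+1}\cdot\frac{d_j^2\,d_{N-j}}{d_{N+j}}\ge\frac1{2N(4N+1)},\qquad 0\le j\le N.
\]
Hence $\|\Pi W\Pi\|_{\rm HS}^2\ge\|W\|^2/(16\pi)$. This proves the estimate and the injectivity of $W\mapsto\Pi W\Pi$. The map is onto, because
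\[
\dim\mathcal W=\sum_{j=0}^N(4j+1)=(N+1)(2N+1)
\]
is the dimension of the space of real symmetric matrices of size $2N+1$.

For the last assertion, let $W^{(n)}$ be the component of $W$ of angular frequency $n$. It belongs to the complexification of $\mathcal W$, on which our map is still injective. The matrix of $\Pi W^{(n)}\Pi$ consists of the entries $A_{mm'}$ with $m-m'=n$. If these vanish, then $W^{(n)}=0$.
\end{proof}

\begin{thebibliography}{KOVW10}

\bibitem[Ada78]{Ad}
J.~C. Adams.
\newblock On the expression of the product of any two Legendre's coefficients by means of a series of Legendre's coefficients.
\newblock {\em Proc. Roy. Soc. London}, 27:63--71, 1878.

\bibitem[Agm82]{Ag}
S.~Agmon.
\newblock {\em Lectures on exponential decay of solutions of second-order elliptic equations}.
\newblock Princeton University Press, Princeton, NJ, 1982.

\bibitem[BCN15]{BCN}
A.-S. Bonnet-Ben Dhia, L.~Chesnel, and S.~A. Nazarov.
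\newblock Non-scattering wavenumbers and far field invisibility for a finite set of incident/scattering directions.
\newblock {\em Inverse Problems}, 31:045006, 2015.

\bibitem[Buk08]{Bu}
A.~L. Bukhgeim.
\newblock Recovering a potential from Cauchy data in the two-dimensional case.
\newblock {\em J. Inverse Ill-Posed Probl.}, 16:19--33, 2008.

\bibitem[CdV88]{CdV}
Y.~Colin de Verdi\`ere.
\newblock Sur une hypoth\`ese de transversalit\'e d'Arnold.
\newblock {\em Comment. Math. Helv.}, 63:184--193, 1988.

\bibitem[CK13]{CK}
D.~Colton and R.~Kress.
\newblock {\em Inverse acoustic and electromagnetic scattering theory}.
\newblock Springer, New York, third edition, 2013.

\bibitem[CLT11]{CLT}
H.~Chen, U.~Leonhardt, and T.~Tyc.
\newblock Conformal cloak for waves.
\newblock {\em Phys. Rev. A}, 83:055801, 2011.

\bibitem[Fan61]{Fa}
U.~Fano.
\newblock Effects of configuration interaction on intensities and phase shifts.
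\newblock {\em Phys. Rev.}, 124:1866--1878, 1961.

\bibitem[GKLU11]{GKLU}
A.~Greenleaf, Y.~Kurylev, M.~Lassas, and G.~Uhlmann.
\newblock Approximate quantum and acoustic cloaking.
\newblock {\em J. Spectr. Theory}, 1:27--80, 2011.

\bibitem[KOVW10]{KOVW}
R.~V. Kohn, D.~Onofrei, M.~S. Vogelius, and M.~I. Weinstein.
\newblock Cloaking via change of variables for the Helmholtz equation.
\newblock {\em Comm. Pure Appl. Math.}, 63:973--1016, 2010.

\bibitem[Leo06]{Le}
U.~Leonhardt.
\newblock Optical conformal mapping.
\newblock {\em Science}, 312:1777--1780, 2006. Preprint version: arXiv:physics/0602092.

\bibitem[LSV10]{LSV}
E.~Lakshtanov, B.~D. Sleeman, and B.~Vainberg.
\newblock High frequency scattering by a classically invisible body.
\newblock arXiv:1008.3469, 2010.

\bibitem[Nac88]{Na}
A.~I. Nachman.
\newblock Reconstructions from boundary measurements.
\newblock {\em Ann. of Math.}, 128:531--576, 1988.

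\bibitem[NUW13]{NUW}
S.~Nagayasu, G.~Uhlmann, and J.-N. Wang.
\newblock Increasing stability in an inverse problem for the acoustic equation.
\newblock {\em Inverse Problems}, 29:025012, 2013.

\bibitem[Pre26a]{R1}
Increasing stability for inverse medium scattering with multi-frequency data in two dimensions.
\newblock Preprint, arXiv:2612.34623.

\bibitem[Pre26b]{R2}
Stability of the inverse medium problem at a single high frequency in the presence of caustics.
\newblock Preprint, arXiv:2612.42540.

\bibitem[SW86]{SW}
B.~Simon and T.~Wolff.
\newblock Singular continuous spectrum under rank one perturbations and localization for random Hamiltonians.
\newblock {\em Comm. Pure Appl. Math.}, 39:75--90, 1986.

\bibitem[Wen15]{We}
H.~Wen.
\newblock Simple Riemannian surfaces are scattering rigid.
\newblock {\em Geom. Topol.}, 19:2329--2357, 2015.

\bibitem[WM93]{WM}
S.~S. Wang and R.~Magnusson.
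\newblock Theory and applications of guided-mode resonance filters.
\newblock {\em Appl. Opt.}, 32:2606--2613, 1993.

\end{thebibliography}

\end{document}
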